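\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\EL}{\mathbb E_\lambda}
\newcommand{\D}{\mathrm d}
\newcommand{\I}{\mathrm i}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\scp}[2]{\langle #1,#2\rangle}
\let\Im\relax
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Tr}{Tr}
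\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Av}{Av}

\begin{document}
\title{\textbf{The joint law of all eigenvector overlaps\\ of a generalized Wigner matrix}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u_1,\dots,u_N$ be the eigenvectors of a real generalized Wigner matrix and let $A$ be a deterministic traceless symmetric matrix. We describe the $N(N+1)/2$ overlaps $\scp{u_k}{Au_\ell}$ simultaneously.
\begin{itemize}
\item[$(i)$] Uniformly over products of intervals, they are asymptotically independent Gaussians once the stable rank of $A$ exceeds a power of $\log N$. In particular the largest normalized overlap has Gumbel fluctuations. For a bounded number of overlaps it is enough that the stable rank diverges.
\item[$(ii)$] The covariances are computed for every $A$ and all indices. When $A$ has macroscopic rank they can depend on the variance profile and on both energies.
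\end{itemize}
The proof writes the overlaps along the Dyson Brownian motion as quadratic forms in the signs of the initial eigenvectors.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $W$ be an $N\times N$ real symmetric random matrix with eigenvalues $\lambda_1\le\dots\le\lambda_N$. Fix a measurable choice of orthonormal eigenvectors, multiply them by independent uniform signs, and call the result $u_1,\dots,u_N$. Let $\cA$ be the set of deterministic real symmetric matrices with $\Tr A=0$ and $\|A\|_\HS^2=\Tr A^2=1$. We study the overlaps
\[
p_{k\ell}(A)=N\scp{u_k}{Au_\ell},\qquad A\in\cA .
\]
The operator norm is $\|A\|$, so $\|A\|^{-2}$ is the stable rank. The basic example comes from the projection $\Pi_I$ on a set $I$ of coordinates:
\begin{equation}\label{eq:AI}
A_I=n_I^{-1/2}\Big(\Pi_I-\frac{|I|}N\mathrm{Id}\Big),\qquad n_I=|I|\Big(1-\frac{|I|}N\Big).
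\end{equation}
For the Gaussian Orthogonal Ensemble the eigenbasis is Haar distributed. If $\|A\|\to0$, finitely many $p_{k\ell}(A)$ are then asymptotically independent Gaussians of variance $1+\delta_{k\ell}$. For chaotic quantum systems, Srednicki's ansatz \cite{Sre} predicts more generally that the matrix of overlaps looks like noise multiplied by a smooth function of the two energies.

Beyond the Gaussian case, the size of the overlaps is well understood. The bound $|p_{k\ell}(A)|\le N^{o(1)}$ is called quantum unique ergodicity or eigenstate thermalization. Following \cite{BYY}, versions of it were proved for Wigner matrices \cite{CES1,CES3,CEH}, for variance profiles \cite{BL1,ADXY,ER} and for correlated entries \cite{EHR}.

Less is known about their law. Benigni \cite{Ben} considered generalized Wigner matrices and $A=A_I$ with $N^\vartheta\le|I|\le N^{1-\vartheta}$. Using a Fermionic version of the eigenvector moment flow of Bourgade and Yau \cite{BY}, he proved that for $k\ne\ell$ the variables $p_{kk}$ and $p_{\ell\ell}$ decorrelate and that $\E p_{k\ell}^2\to1$. In the same setting Benigni and Lopatto \cite{BL1} showed that a single $p_{kk}$ is asymptotically Gaussian. For identically distributed entries, diagonal overlaps of general observables were treated in the bulk by Cipolloni, Erd\H os and Schr\"oder \cite{CES2,CES3}, and at the edge in \cite{BCLX}. The closest result to ours is that of Benigni and Cipolloni \cite{BC}, which builds on \cite{MY}. It gives joint Gaussianity of a \emph{fixed} number of \emph{bulk} overlaps, for identically distributed entries and $\|A\|\le N^{-\vartheta}$. Adhikari, Dubova, Xu and Yin \cite{ADXY} observed from a two-resolvent computation that, with a variance profile, covariances of full rank observables should depend on the indices.

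There is also recent progress on eigenvector entries. Benigni and Lopatto \cite{BL3} obtain joint normality of finitely many projections anywhere in the spectrum, and of up to $N^{1/2-\vartheta}$ projections if the matrix entries are smooth. Gumbel laws for the largest entry are proved in \cite{BBS,BL3,Osm}.

We obtain the joint law of all the overlaps, edges included, under the assumptions on $W$ made in \cite{Ben}. To our knowledge this is new already for identically distributed entries and bulk indices.

\subsection{Main algebraic result: overlaps as a Rademacher chaos}

\begin{definition}
Let $B$ be a symmetric matrix whose entries $B_{ij}$, $i\le j$, are independent Brownian motions of variance $(1+\delta_{ij})s$. The Dyson Brownian motion started at $H_0$ solves
\begin{equation}\label{eq:dbm}
\D H_s=N^{-1/2}\D B_s-\tfrac12H_s\D s .
\end{equation}
Its ordered eigenvalues are $\lambda(s)=(\lambda_k(s))_k$.
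\end{definition}

The signs of eigenvectors are usually randomized only to remove an ambiguity. Here they produce the Gaussian fluctuations, through the following elementary identity.

\begin{proposition}\label{prop:chaos}
Let $H_0$ have simple spectrum and an $H_0$-measurable eigenbasis $V=(v_1,\dots,v_N)$. One can construct \eqref{eq:dbm}, orthogonal matrices $O(s,s')$, and a uniform vector $\eps\in\{\pm1\}^N$ independent of $\cH=\sigma(H_0,\lambda(\cdot),O(\cdot,\cdot))$, such that $U_t=V\diag(\eps)O(0,t)$ is an eigenbasis of $H_t$ with independent uniform signs. With $O=O(0,t)$ and $\hat A=V^\top AV$, the overlaps of $H_t$ are
\begin{equation}\label{eq:chaos}
p_{k\ell}(A)=\scp{\eps}{M^{k\ell}(A)\eps}+d^{k\ell}(A),
\end{equation}
where
\[
M^{k\ell}_{ij}(A)=\frac N2\mathbf 1_{i\ne j}\hat A_{ij}(O_{ik}O_{j\ell}+O_{i\ell}O_{jk}),\qquad
d^{k\ell}(A)=N\sum_i\hat A_{ii}O_{ik}O_{i\ell}.
\]
\end{proposition}

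The dynamics therefore only has to supply a law of large numbers for the coefficients. Such a statement can hold with overwhelming probability, hence for all $k,\ell$ at once.

\subsection{Main analytical results: joint law and covariance of the overlaps}

\begin{definition}\label{def:gw}
A generalized Wigner matrix is a real symmetric matrix whose entries $w_{ij}$, $i\le j$, are independent and centered, with variances $S=(s_{ij})$ such that $c/N\le s_{ij}\le C/N$ and $\sum_js_{ij}=1$, and with $\E|\sqrt Nw_{ij}|^q\le C_q$ for every $q$.
\end{definition}

Let $\gamma_k\in[-2,2]$ be the $k/N$-quantile of the semicircle law, and let $P_n(2\cos\phi)=\sin((n+1)\phi)/\sin\phi$ be the Chebyshev polynomials. Put $\cS[X]=\diag\big(\sum_js_{ij}X_{jj}\big)_i$. For $A,A'\in\cA$ define
\begin{equation}\label{eq:sigma}
\sigma_{k\ell}(A,A')=\sum_{n\ge0}P_n(\gamma_k)P_n(\gamma_\ell)\Tr\big(\cS^n[A]A'\big),\qquad
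\tilde p_{k\ell}(A)=\frac{p_{k\ell}(A)}{\sqrt{(1+\delta_{k\ell})\sigma_{k\ell}(A,A)}} .
\end{equation}
Since $s_{ij}\ge c/N$, the self-adjoint map $\cS$ has norm at most $1-c$ on traceless matrices with the norm $\|\cdot\|_\HS$. So the series converges geometrically and is Lipschitz in $(\gamma_k,\gamma_\ell)$. The spectral theorem and the classical identity
\begin{equation}\label{eq:mehler}
\sum_{n\ge0}r^nP_n(2\cos\phi)P_n(2\cos\phi')=\frac{1-r^2}{|1-re^{\I(\phi+\phi')}|^2\,|1-re^{\I(\phi-\phi')}|^2}
\end{equation}
show that $\sigma_{k\ell}(A,A)$ is bounded above and below by positive constants.

\begin{theorem}\label{theo:main}
There is an absolute constant $c_0>0$ with the following property. Let $W$ be a generalized Wigner matrix and $J$ any nonempty subset of $\{(k,\ell):1\le k\le\ell\le N\}$. For $\alpha\in J$ let $A_\alpha\in\cA$, and put $\mu=\max_\alpha\|A_\alpha\|$. Then for all intervals $R_\alpha\subset\mathbb R$,
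\[
\Big|\P\big(\tilde p_\alpha(A_\alpha)\in R_\alpha\text{ for all }\alpha\in J\big)-\prod_{\alpha\in J}\P(\mathcal N\in R_\alpha)\Big|
\le C\big(\mu\log^4(2|J|)\big)^{1/3}+CN^{-c_0}.
\]
Here $\mathcal N$ is a standard Gaussian and $C$ depends only on the constants in Definition \ref{def:gw}.
\end{theorem}

The second theorem concerns moments and allows several observables on the same pair of indices. Let $Z_{k\ell}(A)$ be the centered Gaussian field with covariance
\begin{equation}\label{eq:cov}
\E Z_{k\ell}(A)Z_{k'\ell'}(A')=(\delta_{kk'}\delta_{\ell\ell'}+\delta_{k\ell'}\delta_{\ell k'})\,\sigma_{k\ell}(A,A').
\end{equation}

\begin{theorem}\label{theo:moments}
Let $W$ be a generalized Wigner matrix. For every $n$, all $A_1,\dots,A_n\in\cA$ and all indices,
\[
\Big|\E\prod_{j=1}^np_{k_j\ell_j}(A_j)-\E\prod_{j=1}^nZ_{k_j\ell_j}(A_j)\Big|\le C_n\Big(\mathbf 1_{n\ge3}\max_j\|A_j\|+N^{-c_0}\Big).
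\]
\end{theorem}

For \eqref{eq:AI} we have $\|A_I\|\le n_I^{-1/2}$. The diagonal of $A_I$ has $\ell^1$ norm $2\sqrt{n_I}$, which gives $\sigma_{k\ell}(A_I,A_I)=1+\cO(n_I/N)$. The case $n=2$ thus contains the decorrelation and variance theorem of \cite{Ben}, and it computes the covariances for all $1\le|I|\le N-1$.

When $n_I\asymp N$ the variance is not universal. Split the indices in two halves, let $s_{ij}=(1+r)/N$ inside each half and $(1-r)/N$ across, with $|r|<1$, and let $I$ be one half. Then $\sigma_{k\ell}(A_I,A_I)$ is the kernel \eqref{eq:mehler}. For $k=\ell$ it equals $(1-r^2)^{-1}$ at the center of the spectrum and $(1+r)(1-r)^{-3}$ at the edges.

\begin{corollary}\label{cor:gumbel}
If $|J|\to\infty$ and $\|A\|\log^4|J|\to0$, then for all $x\in\mathbb R$,
\[
\P\Big(\max_{\alpha\in J}\tilde p_\alpha(A)^2\le2\log|J|-\log\log|J|-\log\pi+x\Big)\to\exp(-e^{-x/2}).
\]
If the off-diagonal variances are all equal and $\|A\|\log^4N\to0$, then
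\[
\P\Big(\max_{k,\ell}N^2\scp{u_k}{Au_\ell}^2\le4\log N-\log\log N+x\Big)\to\exp\big(-e^{-x/2}/\sqrt{8\pi}\big).
\]
\end{corollary}

The last limit replaces the factor $N^{o(1)}$ in eigenstate thermalization by the sharp value $2\sqrt{\log N}$.

\begin{remark}
For bounded $|J|$ the condition $\mu\to0$ is necessary. Indeed, for the GOE $p_{kk}(A)$ is close to a Gaussian quadratic form with fourth cumulant $48\Tr A^4$. For the full set of pairs, products of intervals cannot be replaced by convex sets, because $\sum_kp_{kk}(A)=0$. We do not claim that the exponents in Theorem \ref{theo:main} are optimal, and we treat only real matrices.
\end{remark}

\subsection{Organization of the paper}

Section \ref{sec:alg} proves Proposition \ref{prop:chaos} and a martingale bound obtained by running the eigenvector flow backward. Section \ref{sec:apriori} contains the a priori estimates. The main one, Proposition \ref{prop:prop}, describes the products $O_{ik}O_{i\ell}$. It uses the maximum principle of \cite{BY} and the method of characteristics as in \cite{Bou,Ben}.

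Section \ref{sec:relax} derives the Gaussian approximation for $H_t$ from \eqref{eq:chaos}. The use of smooth maxima in high dimension is due to Chernozhukov, Chetverikov and Kato \cite{CCK}, and was adapted to multilinear forms by Koike \cite{Koi}.

Section \ref{sec:proof} removes the Gaussian component by the four moment method \cite{TV,KY}. That method needs isolated eigenvalues, and one cannot expect all $N$ of them to be isolated. We therefore show that a small gap and a large overlap rarely occur together. Osman \cite{Osm} uses this idea for eigenvector entries, and comparisons of small probabilities appear earlier in \cite{BL2,EX}.

\section{Proof of Proposition \ref{prop:chaos}}\label{sec:alg}

\subsection{Construction of the flow}

Take $H_0$, $\eps$ and a copy $\widetilde B$ of $B$ to be independent. Let $\lambda$ be the strong, non-colliding solution of
\[
\D\lambda_k=\frac{\D\widetilde B_{kk}}{\sqrt N}+\Big(\frac1N\sum_{\ell\ne k}\frac1{\lambda_k-\lambda_\ell}-\frac{\lambda_k}2\Big)\D s
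\]
started at the spectrum of $H_0$. Define an antisymmetric process $\Xi$, and $O(s,\cdot)$ in the Stratonovich sense, by
\[
\D\Xi_{\ell k}=\frac{\D\widetilde B_{k\ell}}{\sqrt N(\lambda_k-\lambda_\ell)},\qquad \D O(s,\cdot)=O(s,\cdot)\circ\D\Xi,\qquad O(s,s)=\mathrm{Id}.
\]
Then $U_s=V\diag(\eps)O(0,s)$ is the Dyson vector flow, $O(s,s')=U_s^\top U_{s'}$, and $\eps$ is independent of $\cH$. By \cite[Theorem 2.3]{BY}, given $(H_0,\eps)$ the process $H_s=U_s\diag(\lambda(s))U_s^\top$ has the law of \eqref{eq:dbm}. This law does not involve $\eps$, so $\eps$ is also independent of the path $(H_s)$.

The spectrum stays simple. Hence $U_s\diag(\eps)$ is the unique continuous eigenbasis starting at $V$, and it is a function of the path $(H_s)$. The columns of $U_t$ thus carry independent uniform signs. Expanding $(U_t^\top AU_t)_{k\ell}$ gives \eqref{eq:chaos}.\qed

\subsection{Forward and backward equations}

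Write $\EL$ for the expectation given $H_0$ and the path $\lambda$, and put $c_{k\ell}=N^{-1}(\lambda_k-\lambda_\ell)^{-2}$. Under $\EL$ the $\Xi_{k\ell}$, $k<\ell$, are independent Gaussian processes with independent increments of variance $c_{k\ell}\D s$. By It\^o's formula, the equation
\begin{equation}\label{eq:heat}
\partial_sa_k=\sum_{\ell\ne k}c_{k\ell}(a_\ell-a_k)
\end{equation}
is solved by $\EL(U_s^\top XU_s)_{kk}$ for any $H_0$-measurable $X$. Its fundamental solution is $\EL O_{ik}(s_0,s)^2$. More generally, for $\mathbf n\in\mathbb N^N$ the function $f_s(\mathbf n)=\EL\prod_kO_{ik}(s_0,s)^{2n_k}/(2n_k-1)!!$ follows the eigenvector moment flow of \cite{BY}:
\begin{equation}\label{eq:emf}
\partial_sf_s(\mathbf n)=\sum_{k\ne\ell}c_{k\ell}\,n_k(1+2n_\ell)\big(f_s(\mathbf n-e_k+e_\ell)-f_s(\mathbf n)\big).
\end{equation}

\begin{lemma}\label{lem:back}
Let $a$ solve \eqref{eq:heat} with $H_0$-measurable initial data, and let $X_s=\sum_ia_i(s)O_{ik}(s,t)O_{i\ell}(s,t)$. For $t_1\le t$ and $n\ge1$,
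\[
\EL|X_0-X_{t_1}|^{2n}\le C_n\|a(0)\|_2^{2n}\sup_{s\le t_1}\max_{i,j}\EL O_{ij}(s,t)^{4n}.
\]
\end{lemma}

\begin{proof}
Let $v(s),w(s)$ be the columns $k,\ell$ of $O(s,t)$. When $s$ decreases, $O(s,t)$ is multiplied on the left by independent increments. So in reversed time $u=t-s$ we have $\D v=(\circ\,\D\hat\Xi)v$, with $\hat\Xi(u)=\Xi(t)-\Xi(t-u)$, and likewise for $w$. It\^o's formula gives
\[
\D(v_iw_i)=\sum_{j\neq i}c_{ij}(v_jw_j-v_iw_i)\D u+\sum_{j\ne i}(v_iw_j+v_jw_i)\D\hat\Xi_{ij}.
\]
As $c_{ij}$ is symmetric, the drift cancels against the derivative of $a$. Thus $X$ is a martingale in reversed time, and its bracket between $t_1$ and $0$ is
\[
\int_0^{t_1}\sum_{i<j}c_{ij}(a_i-a_j)^2(v_iw_j+v_jw_i)^2\D s .
\]
The weights $c_{ij}(a_i-a_j)^2$ are deterministic under $\EL$. Their total mass is at most $\|a(0)\|_2^2/2$, since $\partial_s\|a\|_2^2=-2\sum_{i<j}c_{ij}(a_i-a_j)^2$. The inequalities of Burkholder--Davis--Gundy and Minkowski conclude.
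\end{proof}

\section{A priori estimates on the dynamics}\label{sec:apriori}

An event holds with overwhelming probability (w.o.p.) if its complement has probability $\cO(N^{-D})$ for every $D$. We write $X\prec Y$, or $X=\cO_\prec(Y)$, if $|X|\le N^{\vartheta}Y$ w.o.p.\ for every $\vartheta>0$, uniformly in all indices and observables. For polynomially bounded $X$ and deterministic $Y\ge N^{-C}$, this passes to conditional expectations by Markov's inequality. We take $N$ large and set
\[
t=N^{-\theta},\qquad\tau=t^{28},\qquad\eta=\tau^3,\qquad K=\lceil N^\xi\rceil,\qquad0<\xi\ll\delta\ll\theta\ll1 .
\]
Every $C$ that appears as an exponent below is an absolute constant. For all of them, we take $\theta$ so small that $t^{-C}\le N^{-1/100}$, then $\delta$ so small that $N^{C\delta}\le t^{-1/2}$, then $\xi$ so small that $K^C\le N^{\delta/2}$.

Call a matrix \emph{admissible} if it is a generalized Wigner matrix times a deterministic scalar $1+\cO(1/N)$. We always take $H_0$ admissible with almost surely simple spectrum. Then each $H_s$ is admissible.

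\subsection{Local laws}

Let $G(z)=(H-z)^{-1}$ and let $m$ be the Stieltjes transform of the semicircle law, so that $z=-m-1/m$. The function $m$ is $\frac12$-H\"older on the closed upper half-plane. On $\mathcal D=\{|z|\le5,\ |\Im z|\ge\eta\}$ we have $|\Im m|\ge c\eta$ and $|m|\le1-c\eta$. Put $\Delta_k=N^{-2/3}\min(k,N+1-k)^{-1/3}$. We need the following weakened forms of known results.

\begin{theorem}\label{theo:ll}
Let $H$ be admissible. For deterministic unit vectors $q,q'$, deterministic matrices $X$ and $z\in\mathcal D$,
\begin{gather}
\lambda_k-\gamma_k\prec\Delta_k,\qquad\scp q{u_k}\prec N^{-1/2},\label{eq:rig}\\
\scp q{(G-m)q'}\prec\eta^{-2}N^{-1/2},\qquad\Tr\big((G-m)X\big)\prec\eta^{-2}\|X\|.\label{eq:ll}
\end{gather}
\end{theorem}

The first bound is from \cite{EYY2,EKYY}, the next two are from \cite{BEKYY}, and the last is from \cite{EKS,AEKS}. The scalar factor moves $G$ by $\cO_\prec(\eta^{-2}/N)$ in norm, which is harmless. By a grid argument, rigidity and the resolvent bounds hold for $H_s$ simultaneously in $s\le t$ and $z\in\mathcal D$. The eigenvalues of $A\in\cA$ exceeding $N^{-1/4}$ in modulus have absolute sum at most $N^{1/4}$. Using the first bound in \eqref{eq:ll} for them and the second for the rest, we get
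\begin{equation}\label{eq:trGA}
\Tr GA\prec\eta^{-2}N^{-1/4}.
\end{equation}

Call a spectrum \emph{rigid} if $|\lambda_i-\gamma_i|\le K\Delta_i$ for all $i$. We have $\gamma_{j+1}-\gamma_j\asymp\Delta_j\ge1/N$ and $\Delta_j\ge\Delta_k(1+|j-k|)^{-1/3}$. Hence $|\gamma_i-\gamma_k|\ge c|i-k|^{2/3}\max(\Delta_i,\Delta_k)$, and for a rigid spectrum
\begin{equation}\label{eq:count}
|\lambda_i-\gamma_k|\ge c\max\big(|i-k|^{2/3}\Delta_k,\ |i-k|/N\big)\gg K\Delta_k\qquad\text{if }|i-k|\ge K^2 .
\end{equation}

The deterministic term in the next lemma appears in \cite{ADXY}. We need Hilbert--Schmidt errors up to the edge, but we can lose powers of $\eta$, so the proof is short.

\begin{lemma}\label{lem:two}
Let $H$ be admissible with variance map $\cS$. For $z_1,z_2\in\mathcal D$ and $A,A'\in\cA$, with $G_j=G(z_j)$ and $m_j=m(z_j)$,
\[
\Tr G_1AG_2A'=\sum_{n\ge0}(m_1m_2)^{n+1}\Tr\big(\cS^n[A]A'\big)+\cO_\prec(t^{-C}N^{-1/2}).
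\]
\end{lemma}

\begin{proof}
Let $R=G_1AG_2$, and let $r_a$ be the sum of the Euclidean norms of its row $a$ and its column $a$, so that $\sum_ar_a^2\le4\eta^{-4}$. Let $E=E^{ab}$ have ones at $(a,b)$ and $(b,a)$ and zeros elsewhere. If primes refer to $H+xE$, then $R'=(1-xG_1'E)R(1-xEG_2')$. Therefore, in trace norm,
\begin{equation}\label{eq:exp}
R'=R-x(G_1ER+REG_2)+\cO\big(x^2\eta^{-2}(r_a+r_b)\big).
\end{equation}

\emph{Concentration.} Let $Y=\Tr RX$ and let $Y^{ab}$ be its value after resampling $H_{ab}$. The moment Efron--Stein inequality \cite{BBLM} states that $\|Y-\E Y\|_{L^q}\le C_q\|(\sum_{a\le b}|Y-Y^{ab}|^2)^{1/2}\|_{L^q}$. In \eqref{eq:exp} we have $x\prec N^{-1/2}$, and the linear term contributes $-x\Tr E(RXG_1+G_2XR)$. Summing squares over $a,b$ gives
\begin{equation}\label{eq:conc}
\Tr(R-\E R)X\prec\eta^{-4}N^{-1/2}\|X\| .
\end{equation}

\emph{Expectation.} Let $H'_{ab}$ be the resampled entry. Then $\E H_{ab}R=\E H'_{ab}R'$. Insert \eqref{eq:exp} with $x=H'_{ab}-H_{ab}$, take row $b$ and sum over $b$. Row $a$ of $\E HR$ is then
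\[
-\sum_bs_{ab}\,\E\,e_b^\top(G_1E^{ab}R+RE^{ab}G_2)+\cO\Big(\eta^{-2}\sum_b\E|H'_{ab}|x^2(r_a+r_b)\Big).
\]
The errors form a matrix of Hilbert--Schmidt norm $\prec t^{-C}N^{-1/2}$. We write $\approx$ for equality up to such matrices. With $S'$ the off-diagonal part of $S$ and $\odot$ the entrywise product,
\[
\E HR\approx-\E\big[\cS[G_1]R+\cS[R]G_2+(S'\odot G_1)R+(S'\odot R^\top)G_2\big].
\]
The last two terms are $\approx0$ because $s_{ab}\le C/N$. By \eqref{eq:ll}, $\|\cS[G_1]-m_1\|$ and $\|\E G_2-m_2\|$ are $\prec\eta^{-2}N^{-1/2}$. By \eqref{eq:conc}, $\|\cS[R-\E R]\|_\HS\prec\eta^{-4}/N$. Since $HR=AG_2+z_1R$ and $z_1+m_1=-1/m_1$, we obtain $\E R\approx m_1m_2(A+\cS[\E R])$. It remains to invert $1-m_1m_2\cS$, whose inverse has norm $\cO(1/\eta)$.
\end{proof}

For $z=y+\I\eta$ with $|y|\le3$, define the characteristic $z_s$ by $m(z_s)=\zeta:=e^{-s/2}m(z)$. Then $\partial_sz_s=m(z_s)+z_s/2$ and $\Im z_s\ge\eta$. Set
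\begin{equation}\label{eq:kappa}
\kappa_s(x,y)=\frac{\Im(x-z_s)^{-1}}{\Im m(z_s)}=\frac{1-|\zeta|^2}{|1+\zeta x+\zeta^2|^2},\qquad h_k(x)=\kappa_t(x,\gamma_k).
\end{equation}
This is the variance profile of eigenvectors along the flow, as in \cite{BHY}. For $s\in[t/2,t]$ and $|x|\le2+N^{-1/2}$ we have $|1+\zeta x+\zeta^2|\ge(1-|\zeta|)^2-N^{-1/2}\ge ct^2$. In this range,
\begin{equation}\label{eq:holder}
0\le\kappa_s\le Ct^{-4},\qquad|\kappa_s(x,y)-\kappa_{s'}(x,y')|\le Ct^{-6}\big(|s-s'|+|y-y'|^{1/2}\big).
\end{equation}

\begin{lemma}\label{lem:char}
Let $G_s$ be the resolvent of $H_s$. Simultaneously in $s\le t$, $|y|\le3$ and $i$,
\[
\frac{N\Im\scp{v_i}{G_s(y+\I\eta)v_i}}{\Im\Tr G_s(y+\I\eta)}=\kappa_s(\lambda_i(0),y)+\cO_\prec(t^{-C}N^{-1/2}).
\]
\end{lemma}

\begin{proof}
For $G=G_u(z_{s-u})$, $0\le u\le s$, It\^o's formula gives
\[
e^{u/2}\D(e^{-u/2}G)=-N^{-1/2}G\,\D B\,G+\big[\big(N^{-1}\Tr G-m(z_{s-u})\big)G^2+N^{-1}G^3\big]\D u .
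\]
Test this against $v_i$. The drift is $\prec\eta^{-4}/N$ and the martingale has bracket $\cO(\eta^{-4}/N)$. Hence $e^{-s/2}\scp{v_i}{G_s(z)v_i}=(\lambda_i(0)-z_s)^{-1}+\cO_\prec(t^{-C}N^{-1/2})$. Take imaginary parts, use \eqref{eq:ll} for the denominator, and extend from a grid in $(s,y)$.
\end{proof}

\subsection{The propagator of the eigenvector flow}

Put $c^\eta_{k\ell}=N^{-1}((\lambda_k-\lambda_\ell)^2+\eta^2)^{-1}$, including for $k=\ell$, and $(\Av a)_k=\sum_\ell c^\eta_{k\ell}a_\ell/\sum_\ell c^\eta_{k\ell}$. Let $\Omega$ be the event that $\lambda(s)$ is rigid for all $s\le t$. On $\Omega$ at least $cN\eta^{3/2}$ eigenvalues lie within $\eta$ of any given one, so
\begin{equation}\label{eq:rate}
\sum_\ell c^\eta_{k\ell}\ge c\eta^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:max}
On $\Omega$, for $0\le s_0\le t-\tau$:
\begin{itemize}
\item[(i)] $\EL O_{ik}(s_0,t)^{2n}\le C_n(N\eta^{3/2})^{-n}$ for every $n$;
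\item[(ii)] every solution of \eqref{eq:heat} satisfies
\[
\|a(s_0+\tau)\|_\infty\le\sup_{s_0\le s\le s_0+\tau}\|\Av a(s)\|_\infty+e^{-c/\sqrt\tau}\|a(s_0)\|_\infty .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $F_j(s)\le1$ be the maximum of $f_s(\mathbf n)$ over $\sum_kn_k=j$. At a maximizer all the terms in \eqref{eq:emf} are nonpositive. Keep one occupied site $k$ and lower its rates to $c^\eta_{k\ell}$. The rows of $O$ are unit vectors, so $\sum_\ell f_s(\mathbf n-e_k+e_\ell)\le f_s(\mathbf n-e_k)$. Thus, for almost every $s$,
\[
F_j'\le-c\eta^{-1/2}F_j+(N\eta^2)^{-1}F_{j-1},\qquad F_0=1 .
\]
Since $\tau\eta^{-1/2}=\tau^{-1/2}$ is a positive power of $N$, induction on $j\le n$ gives $F_j(s)\le C_n(N\eta^{3/2})^{-j}$ for $s\ge s_0+j\tau/n$. This is (i). Likewise, at a maximizer of $a$ we have $\partial_sa_k\le-(\sum_\ell c^\eta_{k\ell})(a_k-(\Av a)_k)$. Applying this to $\pm a$ gives (ii).
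\end{proof}

Let $t_1=t-\tau$ and recall that $O=O(0,t)$. Define vectors in $\mathbb R^N$ by
\[
x^{k\ell}_i=O_{ik}O_{i\ell},\qquad\bar x^{k\ell}_i=\sum_j\EL\big[O_{ij}(0,t_1)^2\big]O_{jk}(t_1,t)O_{j\ell}(t_1,t),\qquad\mathring x^{k\ell}=x^{k\ell}-\bar x^{k\ell}.
\]
The first two have $\ell^1$ norm at most $1$.

\begin{proposition}\label{prop:prop}
For $A\in\cA$ and $H_0$-measurable vectors $a$,
\begin{gather}
NO_{ik}^2\prec t^{-C},\qquad N\scp a{\mathring x^{k\ell}}\prec t^{-C}\|a\|_2,\label{eq:noise}\\
N\sum_i\hat A_{ii}\bar x_i^{k\ell}\prec t^{-C}N^{-1/4},\label{eq:bias}\\
N\bar x_i^{k\ell}=\delta_{k\ell}h_k(\lambda_i(0))+\cO_\prec(t).\label{eq:profile}
\end{gather}
\end{proposition}

\begin{proof}
In Lemma \ref{lem:back} with $a(0)=a$ we have $X_0=\scp a{x^{k\ell}}$ and $X_{t_1}=\scp a{\bar x^{k\ell}}$. So \eqref{eq:noise} follows from Lemma \ref{lem:max}(i).

For \eqref{eq:bias}, take $a_j(s)=\EL(U_s^\top AU_s)_{jj}$. Then $(\Av a)_j=\EL[\Im\Tr G_sA]/\Im\Tr G_s$, evaluated at $\lambda_j(s)+\I\eta$. This is $\prec t^{-C}N^{-5/4}$ by \eqref{eq:trGA}. Now use Lemma \ref{lem:max}(ii) and $|X_{t_1}|\le\|a(t_1)\|_\infty$.

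For \eqref{eq:profile}, fix $i$ and put $\phi=\kappa_t(\lambda_i(0),\cdot)$ and $t_0=t-2\tau$. Simultaneously for $t_0\le s\le s'\le t$,
\[
\sum_j(\lambda_j(s)-\lambda_k(s'))^2O_{jk}(s,s')^2=\|(H_s-H_{s'})U_{s'}e_k\|^2\prec\tau .
\]
By \eqref{eq:holder} and Jensen's inequality,
\begin{equation}\label{eq:loc}
\sum_j|\phi(\lambda_j(s))-\phi(\lambda_k(s'))|^2O_{jk}(s,s')^2\prec t^{-12}\tau^{1/2}=t^2 .
\end{equation}
We compare two solutions of \eqref{eq:heat} on $[t_0,t_1]$:
\[
a_k(s)=N\EL O_{ik}(0,s)^2,\qquad b_k(s)=\sum_j\phi(\lambda_j(t_0))\,\EL O_{jk}(t_0,s)^2 .
\]
Lemma \ref{lem:char} and \eqref{eq:holder} give $(\Av a)_k(s)=\phi(\lambda_k(s))+\cO_\prec(t)$. By \eqref{eq:loc}, $b_k(s)=\phi(\lambda_k(s))+\cO_\prec(t)$. By \eqref{eq:rate}, the mean of $(\lambda_\ell-\lambda_k)^2$ with weights $c^\eta_{k\ell}$ is $\cO(\eta^{1/2})\le\tau$. So $(\Av b)_k(s)=\phi(\lambda_k(s))+\cO_\prec(t)$ as well, again by \eqref{eq:holder} and Jensen. Lemma \ref{lem:max}(ii), applied to $a-b$, now yields $a_j(t_1)=\phi(\lambda_j(t_1))+\cO_\prec(t)$. Therefore
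\[
N\bar x_i^{k\ell}=\sum_j\phi(\lambda_j(t_1))O_{jk}(t_1,t)O_{j\ell}(t_1,t)+\cO_\prec(t)=\delta_{k\ell}\phi(\lambda_k(t))+\cO_\prec(t),
\]
by \eqref{eq:loc} and Cauchy--Schwarz. Rigidity lets us replace $\lambda_k(t)$ by $\gamma_k$.
\end{proof}

\subsection{Small gaps}

Level repulsion and overcrowding bounds in the whole spectrum were proved in \cite{BL2} for subexponential entries. The version we need follows from a convexity argument.

\begin{lemma}\label{lem:gap}
For fixed $r\ge1$ and $D$, all $k\le N-r$ and all $\omega\in(0,1]$,
\[
\P\big(\lambda_{k+r}(t)-\lambda_k(t)\le\omega\Delta_k\big)\le CK^4(K^{11}\omega)^r+N^{-D}.
\]
\end{lemma}

\begin{proof}
Put $\upsilon=1-e^{-t}$. Given $H_0$, the density of $\lambda(t)$ is proportional to
\[
\prod_{i<j}(\lambda_j-\lambda_i)\;e^{-N\|\lambda\|_2^2/4\upsilon}\;\mathcal Z(\lambda),\qquad
\mathcal Z(\lambda)=\int_{\mathrm O(N)}\exp\Big(\frac{Ne^{-t/2}}{2\upsilon}\Tr H_0U\diag(\lambda)U^\top\Big)\D U .
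\]
The function $\mathcal Z$ is convex and symmetric. So $\partial_i\mathcal Z(\lambda)$ is nondecreasing in $i$ when $\lambda$ is ordered.

Let $\lambda$ be rigid with $\lambda_{k+r}-\lambda_k\le\omega\Delta_k$. Let $\mathcal I\supset\{k,\dots,k+r\}$ be the smallest interval of indices whose eigenvalues are at distance at least $K^{-2}\Delta_k$ from all the others. By \eqref{eq:count}, $\mathcal I$ contains neither $k-K^2$ nor $k+K^2$. There are thus at most $K^4$ possible $\mathcal I$, and the cluster has diameter at most $3\Delta_k$. If $d_j$ is the distance from $\lambda_j$ to the cluster, then $\sum_{j\notin\mathcal I}d_j^{-2}\le CK^6\Delta_k^{-2}$ by \eqref{eq:count}.

Fix $\mathcal I$, with midpoint $i_0$, and translate $\lambda$ by $\beta_i=K^{-11}\Delta_k(i-i_0)\mathbf 1_{i\in\mathcal I}$. The order is preserved along the way. Since $\beta$ has sum zero and increases on $\mathcal I$, the factor $\mathcal Z$ does not decrease. Since $\sum\beta_i=0$, the Gaussian exponent changes by $\cO(N\Delta_k^2/t)=\cO(1)$. For the same reason,
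\[
\sum_{j\notin\mathcal I}\sum_{i\in\mathcal I}\log\Big(1+\frac{\beta_i}{\lambda_i-\lambda_j}\Big)\ge-\big(3\Delta_k\|\beta\|_1+\|\beta\|_2^2\big)\sum_{j\notin\mathcal I}d_j^{-2}\ge-\frac CK .
\]
All differences inside $\mathcal I$ increase, and $r$ of them grow by a factor at least $(K^{11}\omega)^{-1}$. The translation therefore multiplies the density by at least $c(K^{11}\omega)^{-r}$. The translated set has probability at most $1$, and we sum over $\mathcal I$.
\end{proof}

\subsection{Moment matching}

Given $W$, we now choose $H_0$, by a variant of \cite[Lemma 3.4]{EYY1}. Put $s^0_{ij}=e^ts_{ij}-(e^t-1)(1+\delta_{ij})/N$. Let $\mu_3,\mu_4$ be the third and fourth moments of $w_{ij}/\sqrt{s_{ij}}$, and $q=\mu_4-\mu_3^2\ge1$. Let $X$ be $0$ with probability $1-1/q$, and otherwise the centered variable supported on the two roots of $x^2=\beta x+q$. Its first four moments are $0,1,\beta,\beta^2+q$. Take independent entries
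\[
(H_0)_{ij}=\sqrt{s^0_{ij}}\big(\sqrt{1-t}\,X+\sqrt t\,\mathcal N\big),
\]
with $\beta=(1+\cO(t))\mu_3$ chosen so that $\E(H_t)_{ij}^3=\E w_{ij}^3$. Then $H_0$ is admissible and has a density. The entries of $H_t$ and $W$ have the same first three moments, and their fourth moments differ by $\cO(tN^{-2})$.

Call a matrix \emph{regular} if its spectrum is rigid and $N\|u_i\|_\infty^2\le K$ for all $i$. After Proposition \ref{prop:que} is proved, we also include in this notion that $\max_{i,j}|p_{ij}(A)|\le K$ for the at most $N^2$ observables under study. The next lemma holds with either meaning. The symbol $\partial$ denotes the derivative in any one direction $E^{ab}$.

\begin{lemma}\label{lem:comp}
Let $\Theta$ be a function on symmetric matrices, bounded by a fixed power of $N$. Suppose that at every regular matrix $\Theta$ is positive, is smooth in a neighborhood, and satisfies $|\partial^r\Theta|\le t^{-1/2}\Theta$ for $1\le r\le5$. Then for every $D$,
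\[
|\E\Theta(W)-\E\Theta(H_t)|\le Ct^{1/2}|\E\Theta(H_t)|+N^{-D}.
\]
\end{lemma}

\begin{proof}
Replace the entries of $H_t$ by those of an independent $W$, one at a time. Each intermediate matrix $X$ is generalized Wigner. Let $X^u$ be $X$ with its entries $(a,b)$ and $(b,a)$ multiplied by $u\in[0,1]$.

We claim that w.o.p.\ all the $X^u$ are regular. For fixed $u$, multiplying the entry by $u$ or $\sqrt{2-u^2}$ with equal probabilities gives a generalized Wigner matrix. So $X^u$ is regular w.o.p., even with $K$ replaced by $K_1=\lceil K^{1/4}\rceil$. This holds simultaneously on a grid of mesh $N^{-10}$. By \eqref{eq:count}, an eigenvector at any other $u$ is within $N^{-9}$ of the span of $2K_1^2$ eigenvectors at the nearest grid point. Its entries and overlaps thus obey the required bounds with $CK_1^3\le K$. Rigidity extends by Weyl's inequality, which proves the claim.

As $X_{ab}\prec N^{-1/2}$, Gronwall's lemma gives $\frac12\le\Theta(X^u)/\Theta(X^0)\le2$ for all $u$, w.o.p. Hence, w.o.p.,
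\[
\Theta(X)=\mathbf 1_{X^0\text{ regular}}\Big(\sum_{r\le4}\frac{X_{ab}^r}{r!}\partial^r\Theta(X^0)+\cO\big(|X_{ab}|^5t^{-1/2}\Theta(X^0)\big)\Big).
\]
The matrix $X^0$ is independent of $X_{ab}$. One replacement therefore changes $\E\Theta$ by at most $Ct^{-1/2}(tN^{-2}+N^{-5/2})|\E\Theta(X)|+N^{-D-3}$. There are at most $N^2$ replacements, and the lemma follows by iteration.
\end{proof}

Fix a smooth $\varphi$ with $\mathbf 1_{[-2,2]}\le\varphi\le\mathbf 1_{[-3,3]}$. At a given matrix $H$ put $|X|_1=\sum_{i,j}|\scp{u_i}{Xu_j}|$. This norm is submultiplicative, and
\begin{equation}\label{eq:l1}
|\Tr X|\le|X|_1,\qquad N^2|\Tr XAYA|\le|X|_1|Y|_1\max_{i,j}p_{ij}(A)^2 .
\end{equation}

\begin{lemma}\label{lem:der}
Let $H$ be regular and $f=\varphi((\cdot-y)/\omega)$, with $|y-\gamma_k|\le2K\Delta_k$ and $\omega\le K\Delta_k$. Then $|\partial^rf(H)|_1\le K^C(1+\Delta_k/\omega)^5$ for $0\le r\le5$.
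\end{lemma}

\begin{proof}
In the eigenbasis, the Daletskii--Krein formula expresses the derivative through divided differences:
\[
(\partial^rf(H))_{i_0i_r}=r!\sum_{i_1,\dots,i_{r-1}}f[\lambda_{i_0},\dots,\lambda_{i_r}]E_{i_0i_1}\cdots E_{i_{r-1}i_r},\qquad|E_{ij}|\le2K/N .
\]
Call a node $x_j$ near if $|x_j-y|\le4\omega$, and far otherwise. If all nodes are far, $f[x_0,\dots,x_r]=0$. If not, it equals the divided difference of $f(x)/\prod_{\mathrm{far}}(x-x_j)$ at the near nodes, so it is $\cO(\omega\prod_j(|x_j-y|+\omega)^{-1})$. By \eqref{eq:count}, one near index can be chosen in at most $2K^2$ ways, and it absorbs the factor $\omega$. Each of the other $r$ indices contributes
\[
\frac{2K}N\sum_i\frac1{|\lambda_i-y|+\omega}\le CK\Big(\frac{K^2}{N\omega}+\log N\Big).
\]
Finally, $1/N\le\Delta_k$.
\end{proof}

\subsection{Quantum unique ergodicity}

The next bound is essentially known, see \cite{BL1,CEH,ER,EHR}. It follows quickly from the above in the exact form we need.

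\begin{proposition}\label{prop:que}
For generalized Wigner matrices and $A\in\cA$ we have $\max_{k,\ell}|p_{k\ell}(A)|\prec1$.
\end{proposition}

\begin{proof}
The Hanson--Wright inequality \cite{RV} gives, for any matrix $X$ and $q\ge1$,
\begin{equation}\label{eq:HW}
\|\scp\eps{X\eps}-\Tr X\|_{L^q}\le Cq\|X\|_\HS .
\end{equation}
By \eqref{eq:noise} and \eqref{eq:bias}, both $\|M^{k\ell}(A)\|_\HS$ and $d^{k\ell}(A)$ are $\prec t^{-C}$. So the overlaps of $H_t$ are $\prec t^{-C}$.

Let $f_k=\varphi((\cdot-\gamma_k)/K\Delta_k)$ and $Y_{k\ell}=N^2\Tr f_k(H)Af_\ell(H)A\ge0$. At a regular matrix, $\max p_{ij}^2\le\max Y_{ij}\le4K^4\max p_{ij}^2$. By Lemma \ref{lem:der} and \eqref{eq:l1}, $|\partial^rY_{k\ell}|\le K^C\max Y_{ij}$. By H\"older's inequality, $\Theta=1+\sum_{k,\ell}Y_{k\ell}^n$ then satisfies $|\partial^r\Theta|\le C_nK^CN^{10/n}\Theta$ for $r\le5$. For large fixed $n$, Lemma \ref{lem:comp} gives $\E\Theta(W)\le N^3(K^4t^{-C})^n$. Markov's inequality concludes, since $\theta$ and $\xi$ can be arbitrarily small and $n$ arbitrarily large.
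\end{proof}

From now on $\theta$ and $\delta$ are fixed absolute constants.

\section{Relaxation by the Dyson Brownian motion}\label{sec:relax}

\subsection{The coefficients of the chaos}

\begin{proposition}\label{prop:coef}
Let $A,A'\in\cA$, $M=M^{k\ell}(A)$ and $M'=M^{k'\ell'}(A')$. With overwhelming probability,
\begin{gather}
|d^{k\ell}(A)|\le t,\qquad\max_{i,j}|M_{ij}|\le N^{-19/20},\qquad\|M\|\le2\|A\|+t,\label{eq:coef1}\\
|2\Tr MM'-\E Z_{k\ell}(A)Z_{k'\ell'}(A')|\le t^{1/2}.\label{eq:coef2}
\end{gather}
\end{proposition}

\begin{proof}
Proposition \ref{prop:que}, applied to $H_0$, gives $\hat A_{ij}\prec1/N$. The first two bounds then follow from \eqref{eq:noise} and \eqref{eq:bias}.

\emph{Operator norm.} Let $D_k=\diag(O_{ik})_i$. Up to a diagonal matrix of norm $\prec t^{-C}/N$, $M$ is the symmetric part of $ND_k\hat AD_\ell$. The eigenvalues of $A$ of modulus at most $N^{-1/10}$ contribute $\prec t^{-C}N^{-1/10}$ to its norm. There are at most $N^{1/5}$ other eigenvalues. Let their eigenvectors be the columns of $Q$, and put $\hat Q=V^\top Q$. It suffices to show that $\|N\hat Q^\top D_k^2\hat Q\|\le2$ for all $k$.

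Write $D_k^2=\diag(\bar x^{kk})+\diag(\mathring x^{kk})$. By \eqref{eq:rig} and \eqref{eq:noise}, the second part contributes $\prec t^{-C}N^{-1/2}$ to each entry. By \eqref{eq:profile}, the first part contributes $Q^\top h_k(H_0)Q+\cO_\prec(t)$ in norm. By \eqref{eq:kappa},
\begin{equation}\label{eq:hk}
h_k(H_0)=\frac{\Im G_0(w_k)}{\Im\zeta_k},\qquad\zeta_k=m(w_k)=e^{-t/2}m(\gamma_k+\I\eta),\qquad w_k\in\mathcal D .
\end{equation}
So \eqref{eq:ll} shows that $Q^\top h_k(H_0)Q-\mathrm{Id}$ has entries $\prec t^{-C}N^{-1/2}$. Altogether the norm is at most $1+\cO_\prec(t+t^{-C}N^{-3/10})$.

\emph{Covariance.} Put $T_{ij}=N^2\hat A_{ij}\hat A'_{ij}\prec1$. The terms with $i=j$ are negligible by \eqref{eq:noise}, so
\[
2\Tr MM'=\scp{x^{kk'}}{Tx^{\ell\ell'}}+\scp{x^{k\ell'}}{Tx^{\ell k'}}+\cO_\prec(t).
\]
By \eqref{eq:profile}, each vector decomposes as $x^{k\ell}=\pi+e+\mathring x$. Here $\pi_i=\delta_{k\ell}h_k(\lambda_i(0))/N$ is $H_0$-measurable, $\|e\|_1\prec t$, $\|\pi\|_1\prec1$ and $\|\mathring x\|_1\le2$. Terms containing an $e$ are $\prec t$. Since $\|T\pi\|_2\prec\sqrt N$, terms $\scp{\mathring x}{T\pi}$ are $\prec t^{-C}N^{-1/2}$ by \eqref{eq:noise}. For the term with two vectors $\mathring x$, apply \eqref{eq:noise} to the eigenvectors of $T$, which are $H_0$-measurable. The trace norm of $T$ is at most $\sqrt N\|T\|_\HS\prec N^{3/2}$, so this term is also $\prec t^{-C}N^{-1/2}$. Hence
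\[
2\Tr MM'=(\delta_{kk'}\delta_{\ell\ell'}+\delta_{k\ell'}\delta_{\ell k'})\Tr h_k(H_0)Ah_\ell(H_0)A'+\cO_\prec(t).
\]
By \eqref{eq:hk} and Lemma \ref{lem:two}, the last trace equals
\[
\sum_{n\ge0}\frac{\Im\zeta_k^{n+1}}{\Im\zeta_k}\,\frac{\Im\zeta_\ell^{n+1}}{\Im\zeta_\ell}\,\Tr\big(\cS_0^n[A]A'\big)+\cO_\prec(t),
\]
where $\cS_0$ is the variance map of $H_0$. The function $\Im\zeta^{n+1}/\Im\zeta=\sum_{j=0}^n\zeta^j\bar\zeta^{n-j}$ is $(n+1)^2$-Lipschitz on the closed unit disc. It equals $(-1)^nP_n(\gamma_k)$ at $m(\gamma_k)=\zeta_k+\cO(t)$. Moreover $\|\cS_0-\cS\|=\cO(t)$, and both maps preserve traceless matrices and have norm at most $1-c$ on them. So the series is $\sigma_{k\ell}(A,A')+\cO(t)$.
\end{proof}

\subsection{Gaussian approximation}

\begin{proposition}\label{prop:relax}
Fix at most $N^2$ observables. On an event in $\cH$ of overwhelming probability, their overlaps in the eigenbasis of $H_t$ have the following properties.
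\begin{itemize}
\item[(i)] In the setting of Theorem \ref{theo:main}, let $\tilde p=(\tilde p_\alpha(A_\alpha))_{\alpha\in J}$ and let $Z$ be a standard Gaussian vector in $\mathbb R^J$. If $L\ge1$ and $\sup_x\sum_{\alpha_1,\dots,\alpha_r}|\partial_{\alpha_1}\cdots\partial_{\alpha_r}F(x)|\le L^r$ for $r=1,2,3$, then
\[
|\E[F(\tilde p)\mid\cH]-\E F(Z)|\le CL^2(\mu+t^{1/2})\log(2|J|)+CL^3N^{-1/4}.
\]
\item[(ii)] The bound of Theorem \ref{theo:moments} holds for $\E[\,\cdot\mid\cH]$, with $t^{1/2}$ in place of $N^{-c_0}$.
\item[(iii)] Let $\|A\|\le(\log N)^{-2}$ and let $r$ be fixed. For every set $\Gamma$ of at most $r$ pairs $i\le j$ and every $0\le y\le10\log N$,
\[
\P\Big(\sum_{\alpha\in\Gamma}\tilde p_\alpha(A)^2\ge y\Bigm|\cH\Big)\le C_r(\log N)^re^{-y/2}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
We work on the event where Proposition \ref{prop:coef} holds for all indices and all the observables. Expectations are over $\eps$ and $Z$ only.

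(i) Write $\tilde p_\alpha=Q_\alpha+\cO(t)$ with $Q_\alpha=\scp\eps{M_\alpha\eps}$, and put $\nu=\mu+t^{1/2}$. Then $\|M_\alpha\|\le C\nu$ and $2\Tr M_\alpha M_\beta=\delta_{\alpha\beta}+\cO(t^{1/2})$. Replacing $\tilde p$ by $Q$ costs $\cO(Lt)$.

Let $Y^\alpha=M_\alpha\eps$ and $Y_i=(Y^\alpha_i)_\alpha$. The vector $Y_i$ does not depend on $\eps_i$, and flipping $\eps_i$ turns $Q$ into $Q-4\eps_iY_i$. Since $Q_\alpha=\sum_i\eps_iY_i^\alpha$, we get for smooth $g$
\begin{equation}\label{eq:ibp}
\E Q_\alpha g(Q)=2\sum_{i,\beta}\E\,Y_i^\alpha Y_i^\beta\int_0^1\partial_\beta g(Q-4v\eps_iY_i)\D v .
\end{equation}
Hoeffding's inequality gives $Y_i^\alpha\prec N^{-9/20}$, so $\sum_i\max_\alpha|Y_i^\alpha|^3\prec N^{-7/20}$. By \eqref{eq:ibp} and Gaussian integration by parts,
\[
\Big|\frac{\D}{\D u}\E F\big(\sqrt u\,Q+\sqrt{1-u}\,Z\big)\Big|\le L^2\,\E\max_{\alpha,\beta}\big|2\scp{Y^\alpha}{Y^\beta}-\delta_{\alpha\beta}\big|+CL^3N^{-1/4}.
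\]
We have $\|M_\alpha M_\beta\|_\HS\le C\nu$. By \eqref{eq:HW} with $q\asymp\log(2|J|)$, the expected maximum is at most $C\nu\log(2|J|)$. Integrate over $u\in(0,1)$.

(ii) Let $M_j=M^{k_j\ell_j}(A_j)$ and $Q_j=\scp\eps{M_j\eps}$. These have bounded moments by \eqref{eq:HW}, so the shifts $d^{k_j\ell_j}(A_j)$ cost $\cO(t)$. We have $\E Q_1=0$ and $\E Q_1Q_2=2\Tr M_1M_2$, which settles $n\le2$. For $n\ge3$, \eqref{eq:ibp} and the same estimates give
\[
\E Q_1\cdots Q_n=\sum_{j\ge2}2\Tr(M_1M_j)\,\E\prod_{i\ne1,j}Q_i+\cO\big(\max_j\|A_j\|+t\big).
\]
By \eqref{eq:coef2}, this is Wick's recursion up to the allowed error.

(iii) For a unit vector $b\in\mathbb R^\Gamma$ we have $\sum_\alpha b_\alpha\tilde p_\alpha=\scp\eps{M\eps}+\cO(t)$. Here $M$ has zero diagonal, $\|M\|=\cO((\log N)^{-2})$ and $2\Tr M^2=1+\cO(t^{1/2})$. The form is affine in each $\eps_i$, and $\cosh x\le e^{x^2/2}$. Replacing the signs one at a time by Gaussians thus increases its Laplace transform. For $0\le x\le\sqrt{10\log N}$,
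\[
\E e^{x\scp\eps{M\eps}}\le\det(1-2xM)^{-1/2}\le\exp\big((x^2+Cx^3\|M\|)\Tr M^2\big)\le Ce^{x^2/2}.
\]
So $\P(\scp\eps{M\eps}\ge x)\le Ce^{-x^2/2}$. The unit sphere of $\mathbb R^\Gamma$ has a $(\log N)^{-1}$-net of at most $(3\log N)^r$ points. If $\sum_\alpha\tilde p_\alpha^2\ge y$, some $b$ in the net satisfies $\sum_\alpha b_\alpha\tilde p_\alpha\ge(1-1/\log N)\sqrt y$. A union bound concludes.
\end{proof}

\section{Proof of Theorems \ref{theo:main} and \ref{theo:moments}}\label{sec:proof}

\subsection{Overlaps at a small gap}

Fix a smooth nondecreasing $\psi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $\omega_k=N^{-\delta}\Delta_k$. Let $\mathcal F_k$ be the set of functions $\varphi((\cdot-y)/\omega_k)$ with $y\in\omega_k\mathbb Z$ and $|y-\gamma_k|\le2K\Delta_k$. It has at most $5KN^\delta$ elements. Define the cutoffs
\[
\chi_k(H)=1-\psi\Big(1+\sum_{f\in\mathcal F_k}\psi(\Tr f(H))\Big),\qquad\chi_{k\ell}=\chi_k\chi_\ell .
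\]

\begin{lemma}\label{lem:smooth}
At a regular matrix $H$ we have $|\partial^r\chi_k|\le N^{C\delta}$ for $r\le5$. Moreover, either $\chi_{k\ell}$ vanishes in a neighborhood of $H$, or $u_k,u_\ell$ extend smoothly near $H$ and $|\partial^rp_{k\ell}(A)|\le N^{C\delta}$ for $r\le5$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{lem:der} and \eqref{eq:l1}. If another eigenvalue lies within $\omega_k$ of $\lambda_k$, then some $f\in\mathcal F_k$ equals $1$ in a neighborhood of both. In that case $\chi_k=0$ near $H$.

Otherwise take $f=\varphi(4(\cdot-\lambda_k)/\omega_k)$. For $H'$ near $H$, $f(H')$ is the $k$-th spectral projection, and $u_k(H')=f(H')u_k/\scp{u_k}{f(H')u_k}^{1/2}$. By Lemma \ref{lem:der}, the coordinates of $\partial^ru_k$ in the basis $(u_i)$ have $\ell^1$ norm at most $N^{C\delta}$. The same alternative holds for $\ell$, and all overlaps of $H$ are at most $K$.
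\end{proof}

Suppose that $H_t$ has a rigid spectrum and that the support of some $f\in\mathcal F_k$ contains $r+1$ eigenvalues. By \eqref{eq:count}, $\lambda_{i+r}-\lambda_i\le6\omega_k\le6KN^{-\delta}\Delta_i$ for some $i$ with $|i-k|<K^2$. If $\chi_k<1$, this occurs with $r=1$. Lemma \ref{lem:gap} gives the first bound below, and Lemma \ref{lem:comp} with $\Theta=2-\chi_k$ gives the second:
\begin{equation}\label{eq:bad}
\P(\chi_k(H_t)<1)\le K^CN^{-\delta},\qquad\E[1-\chi_k(W)]\le N^{-\delta/2}.
\end{equation}
Lemma \ref{lem:gap} also provides $r=r(\delta)$ such that, with probability $1-N^{-10}$, each of these supports contains at most $r$ eigenvalues of $H_t$.

\begin{proposition}\label{prop:joint}
Let $\|A\|\le(\log N)^{-2}$ and $0\le y\le10\log N$. For the matrix $W$ and all $k\le\ell$,
\[
\P\big(\chi_{k\ell}\le\tfrac12,\ \tilde p_{k\ell}(A)^2\ge y\big)\le N^{-\delta/2}e^{-y/2}.
\]
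\end{proposition}

\begin{proof}
A single overlap is not stable near a small gap, so we dominate it by a sum over two clusters. For $f\in\mathcal F_k$ and $g\in\mathcal F_\ell$ put
\[
Y_{fg}=\frac{N^2}{2\sigma_{k\ell}(A,A)}\Tr\big[2f(H)Ag(H)A-(fg)(H)A(fg)(H)A\big]
=\sum_{i\le j}\frac{\phi_{ij}\,p_{ij}(A)^2}{(1+\delta_{ij})\sigma_{k\ell}(A,A)},
\]
where $\phi_{ij}=1-(1-f(\lambda_i)g(\lambda_j))(1-f(\lambda_j)g(\lambda_i))\in[0,1]$. Define
\[
\Theta=\sum_{f,g}\frac{(1-\chi_{k\ell})\Tr f(H)\Tr g(H)+N^{-3\delta}}{1+e^{y-Y_{fg}}}\le N^3 .
\]
If the spectrum is rigid, there are $f,g$ with $f(\lambda_k)=g(\lambda_\ell)=1$, and then $Y_{fg}\ge\tilde p_{k\ell}^2$. So $\Theta\ge1/4$ on the event of the proposition.

At a regular matrix, the derivatives of $Y_{fg}$ and of the numerators are at most $N^{C\delta}$, by Lemma \ref{lem:der} and \eqref{eq:l1}. The numerators are at least $N^{-3\delta}$. Each derivative of $x\mapsto(1+e^{y-x})^{-1}$ is bounded by a constant times the function itself. Hence $|\partial^j\Theta|\le N^{C\delta}\Theta$ for $j\le5$. By Lemma \ref{lem:comp}, it remains to show that $\E\Theta(H_t)\le K^CN^{-\delta}e^{-y/2}$.

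Outside an event in $\cH$ of probability $\cO(N^{-10})$, the spectrum of $H_t$ is rigid, Proposition \ref{prop:relax} applies, and at most $r^2$ pairs $i\le j$ have $\phi_{ij}\ne0$. This set of pairs is $\cH$-measurable. On it, $\sigma_{ij}(A,A)=\sigma_{k\ell}(A,A)+\cO(N^{-1/2})$ by \eqref{eq:count}. Proposition \ref{prop:relax}(iii) then gives
\[
\E\big[(1+e^{y-Y_{fg}})^{-1}\mid\cH\big]\le e^{-y}+\int_0^ye^{u-y}\,\P(Y_{fg}>u\mid\cH)\D u\le Ke^{-y/2}.
\]
The numerators are $\cH$-measurable, and their sum is at most $K^C(\mathbf 1_{\chi_{k\ell}<1}+N^{-\delta})$. We conclude with \eqref{eq:bad}. The exceptional event contributes $\cO(N^{-7})$, which is negligible since $e^{-y/2}\ge N^{-5}$.
\end{proof}

\subsection{Conclusion}

We prove both theorems with $c_0=\delta/4$.

\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $\pi_\alpha=\P(\mathcal N\notin R_\alpha)$. We may assume that
\begin{equation}\label{eq:pi}
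\sum_{\alpha\in J}\pi_\alpha\le\log N+1 .
\end{equation}
Indeed, otherwise some $J'\subset J$ has sum in $[\log N,\log N+1]$. Its Gaussian probability is at most $1/N$, so the theorem for $J'$ bounds both probabilities for $J$. With $\Lambda=\log(2|J|)$, we may also assume $\mu\Lambda^4\le1$.

\emph{Step 1: constraints at small gaps can be dropped.} We claim that for $W$,
\begin{equation}\label{eq:drop}
\sum_{\alpha\in J}\P\big(\chi_\alpha\le\tfrac12,\ \tilde p_\alpha\notin R_\alpha\big)\le CN^{-\delta/4}.
\end{equation}
If $|J|\le N^{\delta/4}$, this follows from \eqref{eq:bad}. Otherwise $\mu\le\Lambda^{-4}\le(\log N)^{-2}$. Let $x$ be the distance from $0$ to the complement of $R_\alpha$. Then $\tilde p_\alpha\notin R_\alpha$ implies $|\tilde p_\alpha|\ge x$, and $\pi_\alpha\ge\P(\mathcal N>x)$ because $R_\alpha$ is an interval. Proposition \ref{prop:joint} with $y=\min(x^2,10\log N)$ bounds the term $\alpha$ by $CN^{-\delta/2}(\pi_\alpha\sqrt{\log N}+N^{-5})$. Summing with \eqref{eq:pi} proves \eqref{eq:drop}.

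\emph{Step 2: smoothing and comparison.} Let $\rho=\max\{(\mu\Lambda^{5/2})^{1/3},N^{-\delta}\}$. Let $R_\alpha^+$ and $R_\alpha^-$ be $R_\alpha$ enlarged and shrunk by $\rho$ at each end, and let $R,R^\pm$ be the corresponding boxes. Choose smooth functions $0\le g^-_\alpha\le\mathbf 1_{\mathbb R\setminus R_\alpha}\le g_\alpha^+\le1$, with $r$-th derivatives $\cO(\rho^{-r})$, such that $g^-_\alpha=1$ outside $R^+_\alpha$ and $g^+_\alpha=0$ on $R_\alpha^-$. For $X\in\mathbb R^J$ put
\[
\Psi(X)=1-\psi\Big(\frac1{|J|}\sum_\alpha e^{2\Lambda X_\alpha}\Big).
\]
Then $\Psi(0)=1$, and $\Psi(X)=0$ if some $X_\alpha\ge1/2$. The derivatives of $\psi$ vanish on $[2,\infty)$, so the absolute values of the $r$-th partial derivatives of $\Psi$ sum to $\cO(\Lambda^r)$.

Let $F^\pm(H)$ be the average of $\Psi\big((\chi_\alpha g^\pm_\alpha(\tilde p_\alpha))_\alpha\big)$ over the signs of the eigenvectors of $H$. By \eqref{eq:drop},
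\[
\E F^+(W)-CN^{-\delta/4}\le\P(\tilde p\in R)\le\E F^-(W).
\]
By Lemma \ref{lem:smooth}, $|\partial^rF^\pm|\le N^{C\delta}$ at regular matrices for $r\le5$. Lemma \ref{lem:comp} with $\Theta=1+F^\pm$ gives $\E F^\pm(W)=\E F^\pm(H_t)+\cO(t^{1/2})$.

\emph{Step 3: the Gaussian divisible matrix.} The cutoffs $\chi_\alpha(H_t)$ are $\cH$-measurable. Let $Z$ be a standard Gaussian vector independent of $\cH$. Proposition \ref{prop:relax}(i) with $L=C\Lambda/\rho$ gives
\[
\E F^\pm(H_t)=\E\Psi\big((\chi_\alpha(H_t)g_\alpha^\pm(Z_\alpha))_\alpha\big)+\cO\big(\mu\Lambda^3\rho^{-2}+N^{-\delta}\big).
\]
With the sign $+$, the expectation on the right is at least $\P(Z\in R^-)$. With the sign $-$, it is at most
\[
\P(Z\in R^+)+\sum_\alpha\pi_\alpha\P(\chi_\alpha(H_t)<1)\le\P(Z\in R^+)+N^{-\delta/4},
\]
by \eqref{eq:bad} and \eqref{eq:pi}. Nazarov's inequality \cite[Lemma A.1]{CCK}, applied to $(Z,-Z)$, states that $\P(Z\in R^+\setminus R^-)\le C\rho\sqrt\Lambda$. By the choice of $\rho$, both $\mu\Lambda^3\rho^{-2}$ and $\rho\sqrt\Lambda$ are $\cO((\mu\Lambda^4)^{1/3}+N^{-\delta/4})$.
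\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:moments}]
Take $\xi$ so small that $K^n\le N^{\delta/4}$. Let $F(H)$ be the average of $\prod_j\chi_{k_j\ell_j}p_{k_j\ell_j}(A_j)$ over the signs of the eigenvectors. By Proposition \ref{prop:que} and \eqref{eq:bad}, inserting the cutoffs changes the moment by $\cO(K^nN^{-\delta/2})$, both for $W$ and for $H_t$. By Lemma \ref{lem:smooth}, we may apply Lemma \ref{lem:comp} to $\Theta=2K^n+F$. This gives $\E F(W)=\E F(H_t)+\cO(K^nt^{1/2})$. Proposition \ref{prop:relax}(ii) concludes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gumbel}]
Apply Theorem \ref{theo:main} to symmetric intervals and use $\P(\mathcal N^2>y)\sim\sqrt{2/(\pi y)}\,e^{-y/2}$. For the first threshold $y$ we get $|J|\,\P(\mathcal N^2>y)\to e^{-x/2}$. In the second case $\sigma_{k\ell}(A,A)=1+\cO(1/N)$. The off-diagonal pairs give $\binom N2\P(\mathcal N^2>y)\to e^{-x/2}/\sqrt{8\pi}$, and the diagonal ones give $N\P(2\mathcal N^2>y)\to0$.
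\end{proof}

\end{document}
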